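\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{The Fontaine--Messing range is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

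\begin{document}

\begin{abstract}
In this note, we show that the range $e \cdot i < p-1$, in which mod $p$ \'{e}tale and de Rham
cohomology are known to have the same dimension, is optimal for every ramification index $e$
dividing $p-1$. In particular, for every prime $p$, the integral comparison between crystalline and
\'{e}tale cohomology fails in degree $p$ for a smooth projective $\ZZ_p$-scheme of relative dimension $p$.
We also construct, for every $p$, a smooth projective $\ZZ_p$-scheme which has crystalline torsion
and no $p$-adic \'{e}tale torsion in any degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a $p$-adic field $K$, with perfect residue field $k$ and absolute ramification
index $e$. A smooth proper formal scheme $\XX$ over $\OO_K$ has two kinds of mod $p$ Betti numbers:
\[
h^i_{\et}(\XX) = \dim_{\FF_p} \HH^i_{\et}(\XX_C, \FF_p)
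\quad \text{and} \quad
h^i_{\dR}(\XX) = \dim_k \HH^i_{\dR}(\XX_k/k).
\]
Bhatt--Morrow--Scholze \cite{BMS1} proved that $h^i_{\et} \leq h^i_{\dR}$ always holds.
In small degrees, one has the following older result of Fontaine--Messing and Faltings (for $e=1$)
and Caruso.

\begin{theorem}[{\cite{FM87, Fal89, Car08}; see \cite{Min21, LL23} for formal schemes}]
\label{classical range}
If $e \cdot i < p-1$, then $h^i_{\et}(\XX) = h^i_{\dR}(\XX)$.
\end{theorem}

For $e = 1$ and $i \leq p-2$ the comparison holds with $\ZZ/p^n$-coefficients for all $n$.
It follows by universal coefficients that $\HH^i_{\crys}(\XX_k/W)$ and
$\HH^i_{\et}(\XX_C, \ZZ_p) \otimes W$ are isomorphic for $i \leq p-1$.
In arbitrary degree, Gabber--Li \cite[Theorem 4.8]{GL25} show that if $p^m$ kills the torsion of
$\HH^i_{\et}(\XX_C, \ZZ_p)$, then $p^{m + c(e,i)}$ kills the torsion of $\HH^i_{\crys}(\XX_k/W)$,
where $c(e,i)$ depends only on $e$ and $i$.

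One would like to know whether the restriction in \cref{classical range} reflects geometry or only
the limits of Fontaine--Laffaille theory and its successors. The comparison fails over $\ZZ_2$ and
over certain ramified bases by \cite[Section 2]{BMS1}, and Li--Liu \cite[Section 6]{LL23} give an example on the
boundary $(e, i) = (p-1, 1)$. For odd $p$, we are not aware of an earlier example over an
unramified base where it fails, in any degree. In this paper we show that it fails as soon as the
hypothesis does.

\begin{theorem}[see \cref{sharpness}]
\label{intro sharpness}
Suppose that $e$ divides $p-1$, and let $i \geq 0$. The equality $h^i_{\et}(\XX) = h^i_{\dR}(\XX)$ holds
for all smooth projective $\OO_K$-schemes $\XX$ if and only if $e \cdot i < p-1$.
\end{theorem}

\begin{corollary}[see \cref{degree p}]
For every prime $p$, there is a smooth projective $\ZZ_p$-scheme $\XX$ of relative dimension $p$ such that
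\[
\HH^p_{\crys}(\XX_{\FF_p}/\ZZ_p) \not\cong \HH^p_{\et}(\XX_C, \ZZ_p).
\]
Neither the degree nor the dimension can be lowered.
\end{corollary}

This is the counterpart, for the Fontaine--Messing theorem, of Petrov's result \cite{Pet23} that the
dimension bound in the Deligne--Illusie theorem is necessary.

The starting point of \cite{GL25} is the question of what crystalline torsion can exist when there is
no \'{e}tale torsion. Our second result shows that the absence of ramification does not rule it out.
For $p=2$ this is \cite[Theorem 2.1]{BMS1}.

\begin{theorem}[= \cref{crystalline torsion}]
For every prime $p$, there is a smooth projective $\ZZ_p$-scheme $\XX$ such that
$\HH^j_{\et}(\XX_C, \ZZ_p)$ is torsion free for all $j$, while $\HH^{2p-2}_{\crys}(\XX_{\FF_p}/\ZZ_p)$ is not.
\end{theorem}

Finally, Gabber--Li bound the exponent of the kernel of the specialization map in \'{e}tale cohomology
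in terms of $e$ and the degree. We show in \cref{exponent} that, for odd $p$, any such bound must grow at
least linearly in the degree, already over $\ZZ_p$.

The examples of \cite{BMS1, LL23} come from degenerations of finite flat group schemes of $p$-power order, and by
Raynaud's theorem these are unavailable when $e < p-1$. We degenerate a group \emph{action} instead.
The group $\ZZ/p$ acts freely on $\{x \in \mathbb{G}_m^p \mid \sum x_a = 0\}$ in characteristic $0$.
As this variety is affine of dimension $p-1$, the cohomology of $\ZZ/p$ dies on the quotient from degree $p$ on.
In characteristic $p$ the point $(1, \ldots, 1)$ is fixed, so nothing dies.
Root stacks turn this observation into a smooth proper example, and the Godeaux--Serre method turns
that into a projective one. The geometry occupies \cref{geometry section}. In \cref{prismatic section} we
recall how it is recorded by prismatic cohomology, and the theorems are proved in \cref{applications section}.

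\subsection*{Notations and Conventions}
A $p$-adic field is a complete discretely valued field of characteristic $0$ with perfect residue field
$k$ of characteristic $p$. We write $W = W(k)$, and $C$ is a completed algebraic closure of the field in question.
For a finite extension of $\QQ_p$ we fix an isomorphism $C \cong \mathbb{C}$, and we compute the
cohomology of $C$-varieties topologically. In characteristic $p$, cohomology with $\ZZ/p^n$- or
$\ZZ_p$-coefficients is \'{e}tale cohomology. For a finite group $G$ acting on $T$, we write $\HH^*_G(T, -)$ for the
cohomology of the stack $[T/G]$. For $\XX$ proper, proper base change gives the specialization map
\[
\Sp^j_r \colon \HH^j(\XX_{\bar{k}}, \ZZ/p^r) \cong \HH^j(\XX_{\OO_C}, \ZZ/p^r) \to \HH^j(\XX_C, \ZZ/p^r),
\]
and we put $\Sp^j = \Sp^j_1$.

\section{Some equivariant geometry}
\label{geometry section}

We shall construct two instances of the following.

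\begin{situation}
\label{action situation}
Let $\OO$ be the ring of integers of a finite extension of $\QQ_p$, with residue field $k$.
Let $H = N \rtimes G$, where $G$ is a finite constant group and $N$ is a finite flat $\OO$-group scheme with
connected special fiber. Let $H$ act on a flat projective $\OO$-scheme $Z$, such that
\begin{enumerate}
\item the fiber $Z_C$ is smooth, and $Z_k$ is Cohen--Macaulay of pure dimension $m$;
\item the stack $[Z/H]$ is smooth over $\OO$; and
\item the group $G$ has a fixed point in $Z(\bar{k})$.
\end{enumerate}
\end{situation}

\subsection{Approximation}
The next proposition is a variant of the Godeaux--Serre construction, in the form due to Raynaud;
compare \cite{Ray79}, \cite[Section 2]{BMS1} and \cite{ABM21}.

\begin{proposition}
\label{approximation}
In \cref{action situation}, let $n \geq \max(m,1)$. There exist a smooth projective $\OO$-scheme $\XX$ of
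relative dimension $n$ and a morphism $\XX \to [Z/H]$ with the following properties.
\begin{enumerate}
\item The composite $\XX \to [Z/H] \to BG$ induces injections
$\HH^j(G, \FF_p) \to \HH^j(\XX_{\bar{k}}, \FF_p)$ for $j \leq n$.
If $Z_{\bar{k}}$ has the $\FF_p$-cohomology of a point, these are bijective for $j < n$.
\item If $\HH^*_H(Z_C, \ZZ_p)$ is torsion free, then so is $\HH^*(\XX_C, \ZZ_p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R = \Gamma(H, \OO_H)$ be the regular representation, and let $P$ be the projective space of lines
in $\mathrm{Hom}(\OO^s, R)$. Let $P^{\circ} \subset P$ be the open locus of surjective maps.
An element of $H$ fixing a point of $P^{\circ}$ acts on $R$ by a scalar. That scalar is $1$, as the function $1$ is
invariant, so $H$ acts freely on $P^{\circ}$. Choose $s$ so large that $P \setminus P^{\circ}$ has codimension
greater than $n$ in each fiber.

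The quotient $M = (Z \times P)/H$ is projective over $\OO$. Its open subscheme
$M^{\circ} = (Z \times P^{\circ})/H$ is smooth over $[Z/H]$, hence over $\OO$.
Put $c = \dim M_k - n$, so that $\dim (M \setminus M^{\circ})_k < c$.
By Bertini's theorem over finite fields \cite[Theorem 1.2]{Poo04}, we may successively choose $c$ hypersurface sections of
$M_k$, of arbitrarily large degrees, each of which meets the preceding intersection transversally inside
$M^{\circ}_k$ and lowers the dimension of its part outside $M^{\circ}_k$.
Lift their equations to $\OO$, and let $\XX \subset M$ be the common zero locus.
By properness, $\XX$ is contained in $M^{\circ}$ and is smooth over $\OO$ of relative dimension $n$.
Its preimage $\widetilde{\XX} \subset Z \times P$ is an $H$-torsor over $\XX$. This defines $\XX \to [Z/H]$.

(1) The successive intersections in $(Z \times P)_{\bar{k}}$ have the expected dimension, so they are Cohen--Macaulay.
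On a Cohen--Macaulay projective scheme of pure dimension $t$, a sufficiently negative power of an ample
line bundle has no cohomology in degrees less than $t$. Choosing the degrees large enough, we see that
\[
\HH^j(Z_{\bar{k}}, \OO) = \HH^j((Z \times P)_{\bar{k}}, \OO) \to \HH^j(\widetilde{\XX}_{\bar{k}}, \OO)
\]
is bijective for $j < n$ and injective for $j = n$. Taking Frobenius invariants gives the same statement with
$\FF_p$-coefficients, and the Hochschild--Serre spectral sequence then gives it for $\HH^j_G(-, \FF_p)$.
The map $\widetilde{\XX}_{\bar{k}} \to \widetilde{\XX}_{\bar{k}}/N$ is a universal homeomorphism, and
$\widetilde{\XX}/N \to \XX$ is a $G$-torsor. Hence
$\HH^j_G(\widetilde{\XX}_{\bar{k}}, \FF_p) = \HH^j(\XX_{\bar{k}}, \FF_p)$.
Finally, $\HH^j(G, \FF_p) \to \HH^j_G(Z_{\bar{k}}, \FF_p)$ is split by the fixed point, and it is bijective if
$Z_{\bar{k}}$ is acyclic.

(2) The complement of $\widetilde{\XX}_C$ in $(Z \times P)_C$ is smooth of dimension $n + c$, and it is a union of $c$ affine opens.
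So its $\FF_p$-cohomology vanishes above degree $n + 2c - 1$. By Poincar\'{e} duality, the
$\FF_p$-cohomology of the pair $((Z \times P)_C, \widetilde{\XX}_C)$ vanishes in degrees at most $n$, and so does its
$H$-equivariant version. Consequently the equivariant $\ZZ_p$-cohomology of this pair vanishes in degrees at most $n$ and is torsion free
in degree $n+1$. By the projective bundle formula, $\HH^*_H((Z \times P)_C, \ZZ_p)$ is torsion free.
Thus $\HH^j(\XX_C, \ZZ_p)$ is torsion free for $j \leq n$. The torsion in degree $j$ is dual to the torsion in degree
$2n+1-j$, which takes care of the remaining degrees.
\end{proof}

\subsection{Construction one}
\label{construction one}
In this subsection $G = \ZZ/p$, with generator $g$. Fix a divisor $d$ of $p-1$.

\begin{notation}
Let $F \subset \QQ_p(\zeta_p)$ be the subfield with $[\QQ_p(\zeta_p) : F] = d$, and let $\OO = \OO_F$, so that $k = \FF_p$.
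Write $T^p - 1 = \Phi(T) \Psi(T)$, where $\Phi$ is the minimal polynomial of $\zeta_p$ over $F$.
Let $g$ act on $\OO^{\ZZ/p}$ by shifting the coordinates $x_a$, and put
\[
V = \Psi(g) \cdot \OO^{\ZZ/p}.
\]
This is a $G$-stable direct summand of rank $d$, isomorphic to $\OO[T]/\Phi$.
For $q = p, p^2, \ldots$, define
\[
Z_q = \{ w \in \PP(\OO^{\ZZ/p}) \mid (w_a^q)_a \in V \}, \qquad N_q = \mu_q^{\ZZ/p}, \qquad H_q = N_q \rtimes G.
\]
Here $\PP$ denotes the space of lines, and $N_q$ scales the coordinates $w_a$.
Note that the diagonal $\mu_q \subset N_q$ acts trivially.
\end{notation}

For $d = p-1$ we have $\OO = \ZZ_p$ and $V = \{\sum x_a = 0\}$, so $Z_q$ is the Fermat hypersurface of degree $q$ in $\PP^{p-1}$.

\begin{lemma}
\label{smoothness one}
The pair $(Z_q, H_q)$ is as in \cref{action situation}, with $m = d-1$.
Moreover $Z_{q, \bar{k}}$ has the $\FF_p$-cohomology of a point.
\end{lemma}

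\begin{proof}
The $q$-th power map $Z_q \to \PP(V)$ is finite and flat, so $Z_q$ is flat over $\OO$ with Cohen--Macaulay fibers of dimension $d-1$.
On the special fiber this map is a universal homeomorphism, which gives the last assertion.

Since $\Psi \equiv (T-1)^{p-d}$ over $k$, the space $V_k$ is the kernel of $(g-1)^d$.
In other words, it consists of the polynomial functions $\FF_p \to k$ of degree less than $d$.
It contains the constant function $1$, so $(1 : \cdots : 1) \in Z_q(k)$ is a fixed point of $G$.
By Lagrange interpolation and Nakayama's lemma, any $d$ of the coordinates $x_a$ form a basis of $V^{\vee}$.

Let $x$ be a point of $\PP(V)$, and let $S$ be the set of indices $a$ for which $x_a$ vanishes at $x$. Then $|S| < d$.
Choose $b \notin S$, and let $U \subset \PP(V)$ be the open set on which $x_a$ is invertible for all $a \notin S$.
The functions $x_a/x_b$, for $a \in S$, are part of a coordinate system on the affine space $\{x_b \neq 0\}$.
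Hence the scheme $U' \to U$ obtained by extracting their $q$-th roots is open in an affine space over $\OO$.
Normalizing $w_b = 1$, we see that $Z_q|_U \to U'$ is the torsor of $q$-th roots of the units $x_a/x_b$ with
$a \notin S \cup \{b\}$. It follows that $Z_{q,C}$ is smooth and that
\begin{equation}
\label{local chart}
[Z_q|_U / N_q] \cong [U'/\mu_q^S] \times B\mu_q,
\end{equation}
where the last factor comes from the diagonal subgroup. The right hand side has an fppf cover by the smooth scheme $U'$,
so it is smooth over $\OO$. As $[Z_q/N_q] \to [Z_q/H_q]$ is an \'{e}tale cover, we are done.
\end{proof}

The next statement is the heart of the matter. Its proof is an instance of the comparison between infinite root stacks and
Kato--Nakayama spaces \cite{CSST17}. The use of a hyperplane complement was suggested by F.~Cohen's computation of the cohomology of
configurations of $p$ points in the plane \cite{Coh76}.

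\begin{proposition}
\label{generic vanishing}
Let $j > d$. For $q$ sufficiently large, the map
\[
\HH^j(G, \FF_p) \to \HH^j_{H_q}(Z_{q,C}, \FF_p)
\]
is zero.
\end{proposition}

\begin{proof}
We work over $C$ and omit it from the notation. Let $Y \subset V$ be the open set where all $x_a$ are nonzero,
and let $\pi \colon Y \to \PP(V)$ be the projection. Extracting $q$-th roots of all the $x_a$ defines an $N_q$-torsor over $Y$,
which maps $H_q$-equivariantly to $Z_q$. We obtain $G$-equivariant maps
\[
Y \to [Z_q/N_q] \xrightarrow{\pi_q} \PP(V),
\]
compatible with the transition maps $[Z_{pq}/N_{pq}] \to [Z_q/N_q]$ given by $w \mapsto w^p$. We claim that
\begin{equation}
\label{colimit}
\varinjlim_q R^t\pi_{q*} \FF_p \xrightarrow{\ \cong\ } R^t\pi_* \FF_p \quad \text{for all } t.
\end{equation}

Let $x \in \PP(V)$, take $S$ and $b$ as in the previous proof, and put $r = |S| + 1$.
Let $D$ be a small polydisc centered at $x$, in the coordinates used there. Its preimage in $U'$ is again a polydisc.
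So by \eqref{local chart}, the stack $\pi_q^{-1}(D)$ has the homotopy type of $B(\ZZ/q)^r$.
The functions $x_b$ and $x_a/x_b$, for $a \in S$, identify $\pi^{-1}(D)$ up to homotopy with an $r$-dimensional real torus.
The map $\pi^{-1}(D) \to \pi_q^{-1}(D)$ classifies the $q$-th roots of these functions, so on fundamental groups it is the reduction
$\ZZ^r \to (\ZZ/q)^r$. Inflation from $\ZZ/q$ to $\ZZ/pq$ is bijective on $\HH^0(-, \FF_p)$ and $\HH^1(-, \FF_p)$, and zero in higher degrees.
By the K\"{u}nneth formula we get $\varinjlim_q \HH^*((\ZZ/q)^r, \FF_p) = \HH^*(\ZZ^r, \FF_p)$, which proves \eqref{colimit}.

Sheaf cohomology on the compact space $\PP(V)$ commutes with filtered colimits. Therefore the Leray spectral sequence gives
$\varinjlim_q \HH^*_{N_q}(Z_q, \FF_p) = \HH^*(Y, \FF_p)$, and the Hochschild--Serre spectral sequence gives
\[
\varinjlim_q \HH^*_{H_q}(Z_q, \FF_p) = \HH^*_G(Y, \FF_p).
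\]
The eigenvalues of $g$ on $V$ are primitive $p$-th roots of unity, so $G$ acts freely on $Y$.
Thus $\HH^j_G(Y, \FF_p) = \HH^j(Y/G, \FF_p)$, and this is zero for $j > d$ because $Y/G$ is a smooth affine variety of dimension $d$.
The finite group $\HH^j(G, \FF_p)$ therefore dies at a finite stage of the colimit.
\end{proof}

\subsection{Construction two}
\label{construction two}
The root stacks above have a great deal of \'{e}tale torsion. To avoid it, we take a single root and let $\mu_p$ act by translations on
an auxiliary elliptic curve, a device borrowed from \cite[Section 2]{BMS1}.
In this subsection $\OO = \ZZ_p$, and $G = S_p$ is the symmetric group.

Let $E$ be an elliptic curve over $\ZZ_p$ lifting a curve over $\FF_p$ with exactly $p$ rational points; such a curve exists by Deuring's theorem.
The \'{e}tale quotient of $E[p]$ is then constant, so by duality $\mu_p \subset E$.

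Consider the normal projective toric scheme
\[
B = \{ s^p = x_1 \cdots x_p \} \subset \PP^p_{\ZZ_p},
\]
with torus $T = \{s \neq 0\} = \{x_1 \cdots x_p = 1\}$. The group $G$ permutes the $x_a$, and it commutes with the diagonal subgroup $\mu_p \subset T$.
The fan of $B$ has a smooth projective $G$-invariant subdivision \cite{CHS05}. This gives a $G$-equivariant toric resolution
$\rho \colon B' \to B$, with $B'$ smooth and projective over $\ZZ_p$.

\begin{notation}
Put $Q = \rho^{-1}(\{x_1 + \cdots + x_p = 0\})$ and $Z = (Q \times E)/\mu_p$, where $\mu_p$ acts diagonally, hence freely.
The group $G$ acts on $Z$ through $Q$.
\end{notation}

We record the local structure of $\rho$. The boundary orbits of $B$ are indexed by the nonempty proper subsets $S \subset \{1, \ldots, p\}$:
on the orbit $O_S$ we have $s = 0$, and $x_a = 0$ exactly for $a \in S$. The stabilizer of $O_S$ is the subtorus
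\[
T_S = \{ t \in T \mid t_a = t_b \text{ for all } a, b \notin S \} \cong \mathbb{G}_m^{|S|},
\]
which contains $\mu_p$. Let $o_S \in O_S$ be the point whose nonzero coordinates are equal, and put $F_S = \rho^{-1}(o_S)$.
A splitting $T \cong O_S \times T_S$ identifies $\rho$, over the smallest $T$-stable open neighborhood of $O_S$, with
\[
O_S \times A'_S \to O_S \times A_S.
\]
Here $A_S$ and $A'_S$ are the closures of $T_S$ in this neighborhood and in its preimage. The scheme $A_S$ is affine with fixed point $o_S$,
the scheme $A'_S$ is smooth, and $F_S \subset A'_S$.

\begin{lemma}
\label{smoothness two}
The scheme $Z$ is smooth and projective over $\ZZ_p$, of relative dimension $p-1$, and $G$ has a fixed point in $Z(\FF_p)$.
Thus $(Z, G)$ is as in \cref{action situation}, with $N$ trivial.
\end{lemma}

\begin{proof}
Projectivity is clear. The scheme $Q \cap T$ is a $\mu_p$-torsor over an open subscheme of the hyperplane $\{\sum x_a = 0\} \subset \PP^{p-1}$.
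The corresponding open part of $Z$ is an $E$-torsor over the same base, so it is smooth.

Now take a point $y \in Q$ lying over $O_S$. The subscheme $O_S \times \{\mathrm{pt}\} \subset O_S \times A'_S$ through $y$ maps isomorphically to $O_S$,
and on it the equation of $Q$ becomes $\sum_{a \notin S} x_a = 0$. This equation defines a smooth divisor of $O_S$ in every characteristic.
Hence $Q$ is smooth over $\ZZ_p$ at $y$, and $Z$ is smooth at the corresponding points by fppf descent.

The point $(1, \ldots, 1) \in T(\FF_p)$ lies on $Q$. Together with the origin of $E$, it gives the required fixed point.
\end{proof}

For the rest of this subsection we work over $C$.

\begin{lemma}
\label{even cohomology}
The $\ZZ_p$-module $\HH^*(Q/G, \ZZ_p)$ is free and concentrated in even degrees, and $\mu_p$ acts trivially on it.
\end{lemma}

\begin{proof}
Stratify $Q/G$ by the number $j$ of vanishing coordinates $x_a$, so that $0 \leq j \leq p-2$.
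It suffices to prove the three assertions for the compactly supported cohomology of each stratum.
Indeed, the long exact sequences then break into short ones, and a unipotent automorphism of finite order of a free $\ZZ_p$-module is trivial.

For $j = 0$, the elementary symmetric functions identify the stratum with $\mathbb{A}^{p-2}$, and there is nothing to prove.

Let $j \geq 1$, fix $S$ with $|S| = j$, and put $l = p - j$. Let $D_S = O_S \cap \{\sum x_a = 0\}$.
The stratum is $\rho^{-1}(D_S)/(S_j \times S_l)$, and the group $S_j \times S_l$ has order prime to $p$.
The sheaves $R^t\rho_* \ZZ_p$ are constant on the connected variety $O_S$, with value $\HH^t(F_S, \ZZ_p)$.
The actions of $S_j \times S_l$ and of $\mu_p$ on these sheaves are therefore determined by the actions on the fiber at the fixed point $o_S$.
We make the following observations.
\begin{itemize}
\item The groups $S_j$ and $\mu_p$ act trivially on $O_S$.
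\item The group $S_l$ fixes $T_S$ pointwise, so it acts trivially on $F_S$.
\item The group $\mu_p$ acts on $F_S$ through the connected group $T_S$, so it acts trivially on $\HH^*(F_S, \ZZ_p)$.
\item The module $\HH^*(F_S, \ZZ_p)$ is free and even. To see this, choose a cocharacter of $T_S$ which contracts $A_S$ to $o_S$ and has isolated
fixed points on $A'_S$. The points of $A'_S$ having a limit at infinity are exactly those of $F_S$. So the repelling Bia{\l}ynicki-Birula cells pave $F_S$ by affine spaces.
\item The quotient $D_S/S_l$ is the space of polynomials $z^l + a_2 z^{l-2} + \cdots + a_l$ with $a_l \neq 0$, modulo scaling of the roots.
This is $\mathbb{A}^{l-2}/\mu_l$. Since $p \nmid l$, its compactly supported cohomology is a single $\ZZ_p$ in degree $2l-4$.
\end{itemize}
Taking invariants in the Leray spectral sequence, we find that the compactly supported cohomology of the stratum is
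$\HH^{*-(2l-4)}(F_S, \ZZ_p)^{S_j}$, with trivial action of $\mu_p$.
\end{proof}

\begin{proposition}
\label{generic torsion free}
The module $\HH^*_G(Z_C, \ZZ_p)$ is torsion free.
\end{proposition}

\begin{proof}
We first show that a $p$-cycle $g$ has no fixed point on $Z$. If it fixed the class of $(y, \epsilon) \in Q \times E$, then $gy = y$,
because $\mu_p$ acts freely on $E$. Write $\rho(y) = (x : s)$. Then $x$ is a nonzero eigenvector of $g$, so none of its coordinates vanishes,
and $s \neq 0$. This forces $gx = x$, which contradicts $\sum x_a = 0$ in characteristic $0$.

Hence all stabilizers have order prime to $p$, and $\HH^*_G(Z, \ZZ_p) = \HH^*(Z/G, \ZZ_p)$.
The space $Z/G$ is a fiber bundle over $E/\mu_p$ with fiber $Q/G$. By \cref{even cohomology}, its Leray spectral sequence has
\[
E_2^{a,b} = \HH^a(E/\mu_p, \ZZ_p) \otimes \HH^b(Q/G, \ZZ_p).
\]
These modules are free, and they vanish unless $a \leq 2$ and $b$ is even. So the spectral sequence degenerates, and its abutment is free.
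\end{proof}

\section{Some prismatic cohomology facts}
\label{prismatic section}

Nothing in this section is new. Let $\XX$ be a smooth proper formal scheme over $\OO_K$.
Let $R$ be the derived reduction modulo $p$ of its Breuil--Kisin prismatic cohomology, which is a perfect complex over $k[\![u]\!]$.
Denote by $\tau_j$ the number of cyclic summands of the $u$-power torsion submodule of $\HH^j(R)$.

\begin{proposition}
\label{prismatic facts}
The following hold.
\begin{enumerate}
\item We have $h^j_{\dR}(\XX) - h^j_{\et}(\XX) = \tau_j + \tau_{j+1}$.
\item If $e \cdot (j-1) < p-1$, then $\tau_j = 0$.
\item If $\Sp^j$ is not injective, then $\tau_j > 0$. In that case $h^{j-1}_{\dR}(\XX) > h^{j-1}_{\et}(\XX)$ and $h^j_{\dR}(\XX) > h^j_{\et}(\XX)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the crystalline and \'{e}tale comparisons \cite[Theorem 1.8]{BS22}, the complex $R/^L u$ computes $\HH^*_{\dR}(\XX_k/k)$ up to a Frobenius twist,
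and $\HH^j(R)$ has rank $h^j_{\et}(\XX)$. This gives (1).

Statement (2) is due to Li--Liu \cite{LL23}. It also follows from \cite[Theorem 4.3.(1)]{GL25}, which says that for $j > 0$ the
$u$-power torsion of $\HH^j(R)$ is killed by $u^{\lfloor e(j-1)/(p-1) \rfloor}$.

For (3) we use \cite[Theorem 4.14]{LL23}. It identifies $\ker(\Sp^j)$ with the Frobenius invariants in the base change to $A_{\inf}$ of the
$u$-power torsion of $\HH^j(R)$. So $\tau_j > 0$, and the inequalities follow from (1).
\end{proof}

Note that (1) and (2) recover \cref{classical range}.
Let $t^{\crys}_j$ and $t^{\et}_j$ be the numbers of cyclic summands in the torsion of $\HH^j_{\crys}(\XX_k/W)$ and of $\HH^j_{\et}(\XX_C, \ZZ_p)$.
These two modules have the same rank, so universal coefficients give
\begin{equation}
\label{universal coefficients}
h^j_{\dR}(\XX) - h^j_{\et}(\XX) = (t^{\crys}_j - t^{\et}_j) + (t^{\crys}_{j+1} - t^{\et}_{j+1}).
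\end{equation}

\section{Applications}
\label{applications section}

We begin with the sharpness of the range. Together with \cref{classical range}, the following theorem implies \cref{intro sharpness}.

\begin{theorem}
\label{sharpness}
Let $K$ be any $p$-adic field, and put $d = (p-1)/\gcd(e, p-1)$. For every $i \geq d$, there is a smooth projective $\OO_K$-scheme $\XX$ of relative dimension $i+1$
such that $\Sp^{i+1}$ is not injective and
\[
h^i_{\dR}(\XX) > h^i_{\et}(\XX).
\]
\end{theorem}

\begin{proof}
Suppose first that $K$ is the field $F$ of \cref{construction one}. Choose $q$ as in \cref{generic vanishing} for $j = i+1$.
By \cref{smoothness one}, we may apply \cref{approximation} to $(Z_q, H_q)$ with $n = i+1$. We obtain a scheme $\XX$ with maps
\[
\XX \to [Z_q/H_q] \to B(\ZZ/p).
\]
Pull back a nonzero element of $\HH^{i+1}(\ZZ/p, \FF_p) \cong \FF_p$ to $\XX$. The resulting class is nonzero on $\XX_{\bar{k}}$ by \cref{approximation}.(1),
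and it is zero on $\XX_C$ by the choice of $q$. Thus $\Sp^{i+1}$ is not injective, and \cref{prismatic facts}.(3) gives the inequality.

In general, put $f = \gcd(e, p-1)$, so that $F = \QQ_p((-p)^{1/f})$. As $f$ divides $e$ and is prime to $p$, the field $F$ embeds in a finite unramified extension $K'$ of $K$.
Base change the above example to $\OO_{K'}$, and regard it as a scheme over $\OO_K$.
Its geometric fibers are disjoint unions of conjugates of the original ones, so both conclusions persist.
\end{proof}

\begin{corollary}
\label{degree p}
Suppose that $e$ divides $p-1$, and put $d = (p-1)/e$. There is a smooth projective $\OO_K$-scheme $\XX$ of relative dimension $d+1$ with
$t^{\crys}_{d+1} > t^{\et}_{d+1}$. In particular
\[
\HH^{d+1}_{\crys}(\XX_k/W) \not\cong \HH^{d+1}_{\et}(\XX_C, \ZZ_p) \otimes_{\ZZ_p} W.
\]
\end{corollary}

\begin{proof}
Take $i = d$ in \cref{sharpness}. The left hand side of \eqref{universal coefficients} vanishes for $j < d$ by \cref{classical range}, and there is no torsion in degree $0$.
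By induction, $t^{\crys}_j = t^{\et}_j$ for $j \leq d$. Now apply \eqref{universal coefficients} with $j = d$.
\end{proof}

For $K = \QQ_p$ the degree and the dimension are both equal to $p$, and both are minimal. For the degree this was recalled in the introduction.
If the relative dimension is $n \leq p-1$, then the torsion in a degree $j \geq p$ is dual to the torsion in degree $2n+1-j \leq p-1$, in either theory.
So in that case the two cohomologies are isomorphic in all degrees.

Gabber--Li prove that $\ker(\Sp^j_r)$ is killed by a power of $p$ depending only on $e$ and $j$, see \cite[Proposition 4.5]{GL25}.
The powers of the preceding example give a lower bound for it.

\begin{corollary}
\label{exponent}
Let $p$ be odd. There is a smooth projective $\ZZ_p$-scheme $\XX$ such that, for every $r \geq 1$, the kernel of $\Sp^{rp}_r$ for the product $\XX^r$
contains an element of order $p^r$.
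\end{corollary}

\begin{proof}
Let $\XX$ be the scheme constructed in the proof of \cref{sharpness} for $K = \QQ_p$ and $i = p-1$. Let $\alpha$ be a nonzero element of $\ker(\Sp^p)$.
Since $\XX_{\bar{k}}$ is proper of dimension $p$, its $\FF_p$-cohomology vanishes above degree $p$.
Hence $\alpha$ lifts to some $\tilde{\alpha} \in L = \HH^p(\XX_{\bar{k}}, \ZZ_p)$.

By \cref{smoothness one} and \cref{approximation}.(1), we have $\HH^{p-1}(\XX_{\bar{k}}, \FF_p) = \HH^{p-1}(\ZZ/p, \FF_p)$.
As $p-1$ is even, all these classes lift to $\ZZ_p$-coefficients. Therefore $L$ is free, and $\tilde{\alpha}$ is part of a basis.
The K\"{u}nneth formula in top degree gives
\[
\HH^{rp}(\XX^r_{\bar{k}}, \ZZ/p^r) = L^{\otimes r}/p^r,
\]
and $\tilde{\alpha}^{\otimes r}$ has order $p^r$ in this group. On the other hand, the image of $\tilde{\alpha}$ in $\HH^p(\XX_C, \ZZ_p)$ is divisible by $p$.
So the image of $\tilde{\alpha}^{\otimes r}$ is divisible by $p^r$.
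\end{proof}

We end with the example without \'{e}tale torsion.

\begin{theorem}
\label{crystalline torsion}
For every prime $p$, there is a smooth projective $\ZZ_p$-scheme $\XX$ of relative dimension $2p-2$ such that
$\HH^*_{\et}(\XX_C, \ZZ_p)$ is torsion free and
\[
\HH^{2p-2}_{\crys}(\XX_{\FF_p}/\ZZ_p)_{\mathrm{tors}} \neq 0.
\]
\end{theorem}

\begin{proof}
Apply \cref{approximation}, with $n = 2p-2$, to the pair $(Z, S_p)$ of \cref{smoothness two}.
By \cref{generic torsion free}, the resulting scheme $\XX$ has torsion free $\HH^*_{\et}(\XX_C, \ZZ_p)$.

Let $\gamma \in \HH^n(S_p, \ZZ_p)$ be the top Chern class of the standard representation, which has dimension $p-1$.
Its restriction to $\ZZ/p$ is $(p-1)! \cdot y^{p-1}$, where $y$ generates $\HH^2(\ZZ/p, \ZZ_p)$. So its reduction $\bar{\gamma}$ modulo $p$ is nonzero.
By \cref{approximation}.(1), the class $\bar{\gamma}$ remains nonzero on $\XX_{\bar{k}}$.
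But $\gamma$ is a torsion class, so it vanishes on $\XX_C$, and hence so does $\bar{\gamma}$. Thus $\Sp^n$ is not injective.

By \cref{prismatic facts}.(3) and \eqref{universal coefficients}, we get $t^{\crys}_n + t^{\crys}_{n+1} > 0$.
Poincar\'{e} duality for crystalline cohomology gives $t^{\crys}_n = t^{\crys}_{n+1}$, so both are positive.
\end{proof}

Taking products with powers of an elliptic curve and extending scalars, we see that the constant $c(e,i)$ of \cite{GL25} cannot be taken to be $0$
for any $e$ and any $i \geq 2p-2$.

Three points are left open. When $e$ does not divide $p-1$, there may be degrees between the range of \cref{classical range} and that of \cref{sharpness},
and we do not treat them. For odd $p$, we do not claim that the degree $2p-2$ in \cref{crystalline torsion} is minimal; the minimum is at least $p$.
Lastly, our examples over $\ZZ_p$ have $u$-torsion in degree $p$ of mod $p$ prismatic cohomology, which is the first degree allowed by \cite{LL23}.
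For odd $p$, we do not know whether integral prismatic cohomology can have $u$-torsion in that degree.

\end{document}
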